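\documentclass[12pt]{amsart}
\usepackage{amssymb,amsthm,amsmath}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\RC}{\mathcal R}
\newcommand{\LC}{\mathcal L}
\newcommand{\EC}{\mathcal E}
\newcommand{\SC}{\mathcal S}
\newcommand{\eps}{\varepsilon}
\newcommand{\db}{\bar\partial}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\diag}{\operatorname{diag}}

\begin{document}

\title[Multiplicities and the Weyl remainder]{Multiplicities and the Weyl remainder on domains with arbitrary boundaries}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a Dirichlet eigenvalue $\lambda^2$ of multiplicity $m$ on a simply connected plane domain $\Omega$ satisfies $m(m+1)\le\lambda^2|\Omega|/2\pi$. Nothing is assumed about the boundary, and for every $m$ the inequality is sharp up to the factor $1.45$. The proof is a Pl\"ucker formula whose boundary term is purely topological. A local version shows that eigenvalues of a quasidisc cannot cluster on the scale of the fractal remainder in the Weyl formula. For arbitrary open sets of finite measure in $\R^d$ we also find a necessary and sufficient condition for this formula to have a second term of order $D\in(d-1,d)$. This answers a question of Netrusov and Safarov about H\"older domains.
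\end{abstract}

\maketitle

\section*{Introduction}

Consider the Dirichlet Laplacian on an open set $\Omega\subset\R^d$ of finite measure $|\Omega|$, and denote by $N(\lambda)$ the number of its eigenvalues below $\lambda^2$. The Weyl formula states that
\[
N(\lambda)=W(\lambda)+\RC(\lambda),\qquad W(\lambda):=C_{d,W}|\Omega|\lambda^d,\qquad \RC(\lambda)=o(\lambda^d),
\]
where $(2\pi)^dC_{d,W}$ is the volume of the unit ball. For smooth boundaries $\RC(\lambda)=O(\lambda^{d-1})$ \cite{Se}. For every bounded domain Netrusov and Safarov \cite[Theorem 1.8]{NS} proved that
\begin{equation}\label{NS}
|\RC(\lambda)|\le C_d\,\lambda^{d-1}\int_0^\lambda|\Omega_{1/s}|\,ds,
\end{equation}
where $\Omega_r$ is the inner $r$-neighbourhood of $\partial\Omega$. If the boundary has finite upper Minkowski content in dimension $D\in(d-1,d)$, this gives the bound $O(\lambda^D)$ of \cite{L}. We are concerned with two questions which such estimates leave open: how large the jumps of $\RC$ can be, and when $\RC$ has an asymptotic form.

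The jumps are the multiplicities of the eigenvalues. For disconnected sets they can be as large as $\lambda^D$ \cite{FV}, \cite{LV}. For plane domains the method of nodal lines gives bounds which are linear in the index of the eigenvalue, and so of order $\lambda^2$ \cite{Ch}, \cite{HMN}, \cite{BH}. Chen, Long and Zhang \cite{CLZ} have recently shown that the largest multiplicity of the $k$th eigenvalue, $k\ge3$, is exactly $k$, and that it is attained by discs with holes. To our knowledge, bounds of order $\lambda$ have been available only under assumptions on the boundary, with constants depending on its geometry.

Our main result is that simple connectivity is enough. On every simply connected plane domain the multiplicity satisfies $m(m+1)/2\le W(\lambda)$, and this cannot be improved by more than a small constant factor (Theorems \ref{Tmult} and \ref{Tsharp}). Thus the jumps obey the estimate known for smooth boundaries, however large the remainder itself may be. For quasidiscs, such as snowflake domains, we can also exclude clusters of nearly equal eigenvalues (Theorem \ref{Tcluster}).

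We attach to $m$ eigenfunctions a Wronskian of size $2m$. It solves a Toda equation inside the domain. On the boundary its logarithmic normal derivative is a fixed multiple of the curvature, so that its flux depends only on the topology. The model for this argument is the quaternionic Pl\"ucker formula of Ferus, Leschke, Pedit and Pinkall \cite{FLPP}, which bounds the multiplicities of Dirac operators on closed surfaces. What is new here is the identity at a Dirichlet boundary, its extension to arbitrary boundaries, and its local use. The sequence $\partial u,\partial^2u,\dots$ along the boundary is also the starting point of the proof by Tang and Wang \cite{TW} of P\'olya's inequality $N\le W$ for simply connected plane domains. For multiplicities that inequality gives $m\le W(\lambda)$.

The second question is the Weyl--Berry problem. Berry \cite{B} proposed a second term governed by the Hausdorff measure of $\partial\Omega$. Brossard and Carmona \cite{BC} disproved this, using Brownian motion to study the heat trace. The version with Minkowski content \cite{L} fails as well \cite{FV}, \cite{LP}, even for Jordan domains \cite{E}. Second terms have been computed for special sets assembled from simple pieces \cite{FV}, \cite{LV}, \cite{MV}, \cite{E}. We show that the Minkowski version becomes a necessary and sufficient condition, for all open sets of finite measure, if the ball in the definition of the content is replaced by a Brownian loop (Theorem \ref{TWB}). As an application we prove that the remainder $O(\lambda^{d-\alpha})$ is order sharp on $\mathrm{Lip}_\alpha$-domains, which is one of the open problems in \cite[Section 5]{NS}.

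\section{Notation and main results}

\subsection{Basic notation}
We assume that $d\ge2$ and $|\Omega|<\infty$. A domain is a connected open set. In the plane $W(\lambda)=\lambda^2|\Omega|/4\pi$. A plane domain has $h$ holes if its complement in the Riemann sphere has $h+1$ components. A quasidisc is the image of the unit disc under a quasiconformal homeomorphism of $\C$, which can be chosen conformal in the disc.

For a path $\gamma$ in $\R^d$ starting at the origin put
\[
V(\gamma):=|\{x\in\Omega\;:\;x+\gamma\not\subset\Omega\}|,\qquad \LC(r):=\mathbb E\,V(r\beta),
\]
where $\beta$ is the Brownian bridge from $0$ to $0$ of duration $1$, for the generator $\Delta$. With the closed unit ball in place of $\beta$ one would obtain $|\Omega_r|$.

\subsection{Statement of the results}

\begin{theorem}\label{Tmult}
Let $\Omega\subset\R^2$ be a simply connected domain of finite area. If $\lambda^2$ is a Dirichlet eigenvalue of multiplicity $m$, then
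\[
\frac{m(m+1)}2\le\frac{\lambda^2|\Omega|}{4\pi}.
\]
\end{theorem}

By the Weyl formula, the $k$th eigenvalue of any such domain has multiplicity at most $(1+o(1))\sqrt{2k}$. Let $j_0$ be the first positive zero of the Bessel function $J_0$, so that $j_0^2/4=1.445\ldots$

\begin{theorem}\label{Tsharp}
For every $m\ge1$ and every $A>j_0^2/4$ there is a bounded simply connected plane domain with a Dirichlet eigenvalue $\lambda^2$ of multiplicity $m$ such that
\[
\frac{\lambda^2|\Omega|}{4\pi}\le A\,\frac{m(m+1)}2.
\]
\end{theorem}

\begin{theorem}\label{Tholes}
On a plane domain of finite area with $h$ holes, the multiplicity of a Dirichlet eigenvalue $\lambda^2$ is at most $\sqrt{8(h+1)W(\lambda)}+2h+1$.
\end{theorem}

The next theorem concerns eigenvalues which are close rather than equal.

\begin{theorem}\label{Tcluster}
Let $\Omega$ be a quasidisc with $|\Omega_r|=O(r^{2-D})$, where $1<D<2$. If $\lambda\to\infty$ and $\lambda'/\lambda\to1$, then
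$\RC(\lambda')-\RC(\lambda)=o(\lambda^D)$.
\end{theorem}

\begin{theorem}\label{TWB}
For every open set $\Omega\subset\R^d$ of finite measure and all $\lambda>0$,
\begin{equation}\label{loop}
|\RC(\lambda)|\le C_d\,\lambda^{d-1}\int_0^\lambda\LC(1/s)\,ds.
\end{equation}
Let $d-1<D<d$ and $c\ge0$. Then $\RC(\lambda)=O(\lambda^D)$ if and only if $\LC(r)=O(r^{d-D})$ as $r\to0$. Moreover,
\[
N(\lambda)=C_{d,W}|\Omega|\lambda^d-c\,\lambda^D+o(\lambda^D)
\]
if and only if $r^{D-d}\LC(r)\to(4\pi)^{d/2}\,\Gamma(1+D/2)\,c$ as $r\to0$.
\end{theorem}

\begin{corollary}\label{CHolder}
For every $d\ge2$ and $\alpha\in(0,1)$ there are a bounded $\mathrm{Lip}_\alpha$-domain in $\R^d$ and $c>0$ such that $\RC(\lambda)\sim-c\,\lambda^{d-\alpha}$.
\end{corollary}

\subsection{Conventions}
We identify $\R^2$ with $\C$, so that $\Delta=4\partial\db$. We write $B(x,r)$ for an open disc and $\C_+$ for the upper half-plane. The letters $c,C$ stand for positive constants which may change from line to line.

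Section 2 introduces the Wronskians, and Section 3 uses them to count eigenfunctions locally near a rough boundary. Theorems \ref{Tmult}--\ref{Tholes} are proved in Section 4, which does not depend on Section 3. The other results are proved in Section 5. Section 6 lists some open problems.

\section{Wronskians and related results}

By scaling we take $\lambda=2$, and call $u$ a \emph{solution} if $\partial\db u=-u$. Let $u$ be the column formed by real solutions $u^1,\dots,u^m$. For $n\ge0$ put $u_n:=\partial^nu$ and $u_{-n}:=(-\db)^nu$. Then
\begin{equation}\label{jets}
\partial u_n=u_{n+1},\qquad\db u_n=-u_{n-1},\qquad u_{-n}=(-1)^n\bar u_n,\qquad n\in\mathbb Z.
\end{equation}
Define $M:=m(m+1)/2$ and
\[
Y_n:=\begin{pmatrix}u_n\\u_{n-1}\end{pmatrix},\qquad
\tau:=\det(Y_{1-m},\dots,Y_m),\qquad\omega:=\det(u_1,\dots,u_m).
\]
For $m=1$ we have $\tau=u^2+|\partial u|^2$.

\subsection{The interior and boundary identities}

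\begin{lemma}\label{Ltoda}
The function $\tau$ is real, and $\Delta\log|\tau|\ge-4$ wherever $\tau\ne0$.
\end{lemma}

\begin{proof}
Let $\tau_\pm$ be obtained from $\tau$ by shifting all indices by $\pm1$. By \eqref{jets}, $Y_{1-n}=(-1)^{n-1}J\bar Y_n$, where $J=\left(\begin{smallmatrix}0&I\\-I&0\end{smallmatrix}\right)$ has determinant $1$. The product of $2m$ consecutive signs is $(-1)^m$, and so is the sign of the permutation reversing $2m$ columns. Hence $\tau=\bar\tau$ and $\tau_-=\bar\tau_+$.

Put $a=1-m$, $b=m$ and $[i,j]:=\det(Y_i,Y_{a+1},\dots,Y_{b-1},Y_j)$. Then $\tau=[a,b]$, $\tau_-=[a-1,a]$, $\tau_+=[b,b+1]$, and
\[
\partial\tau=[a,b+1],\qquad\db\tau=-[a-1,b],\qquad\partial\db\tau=-\tau-[a-1,b+1].
\]
The Pl\"ucker relation
\[
[a-1,b]\,[a,b+1]-[a-1,b+1]\,[a,b]=[a-1,a]\,[b,b+1]
\]
gives the Toda equation $\partial\db\log|\tau|=-1+|\tau_+|^2/\tau^2$.
\end{proof}

\begin{lemma}\label{Lbdry}
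Suppose that $u$ is smooth up to a smooth arc $\gamma$ with unit tangent $T$, and that $u=0$ on $\gamma$. Then, on $\gamma$,
\begin{enumerate}
\item $\db\omega=0$, and $i^mT^M\omega$ is real;
\item $|\tau|=|\omega|^2$, and $\nabla\log|\tau|=2\nabla\log|\omega|$ wherever $\omega\ne0$.
\end{enumerate}
\end{lemma}

\begin{proof}
We have $\db\omega=-\det(u_0,u_2,\dots,u_m)=0$. Let $V_j$ be the span of $u_1,\dots,u_j$, with $V_0=\{0\}$. The derivative of $u_n$ along $\gamma$ is $Tu_{n+1}-\bar Tu_{n-1}$. Since $u_0=0$, it follows that $Tu_1=\bar Tu_{-1}$ and, by induction, that
\begin{equation}\label{flag}
u_{-j}\in V_j\quad\text{on }\gamma,
\end{equation}
with smooth coefficients. The vector $\psi=iTu_1$ is real, and its $(j-1)$th derivative along $\gamma$ equals $iT^ju_j$ modulo $V_{j-1}$. So $i^mT^M\omega$ is the ordinary Wronskian of $\psi$, which proves (1).

If $\omega=0$, then by \eqref{flag} the first $m$ rows of the determinant $\tau$ are dependent, and $\tau=0$. Near a point where $\omega\ne0$ put
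\begin{align*}
A&=(u_1,\dots,u_m),& B&=(u_0,\dots,u_{m-1}),\\
A'&=(u_{-1},\dots,u_{-m}),& B'&=(u_0,\dots,u_{1-m}).
\end{align*}
Up to the order of columns, $\tau$ is the determinant of $\left(\begin{smallmatrix}A&B'\\B&A'\end{smallmatrix}\right)$. Therefore
\[
|\tau|=|\omega|^2\,|\det(I-XX')|,\qquad X=A'^{-1}B,\quad X'=A^{-1}B'.
\]
On $\gamma$ the first $j$ columns of either $A$ or $A'$ span $V_j$. Hence $X$ and $X'$ are strictly upper triangular there.

Let a dot denote the derivative in any direction, so that $\dot X=A'^{-1}(\dot B-\dot A'X)$. By \eqref{jets} and \eqref{flag}, the $j$th columns of $\dot B$ and $\dot A'X$ lie in $V_j$. Thus $\dot X$ is upper triangular on $\gamma$, and likewise $\dot X'$. So both $XX'$ and its derivative are strictly upper triangular. Consequently $\det(I-XX')$ equals $1$ and has zero gradient on $\gamma$.
\end{proof}

\subsection{Reflection across an arbitrary boundary}
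Let $B$ be a disc centred on the real axis, $B_+=B\cap\C_+$, and $y=\operatorname{Im}\zeta$. Functions on $B_+$ are extended evenly to $B$.

\begin{lemma}\label{Lreflect}
Let $f$ be a conformal map of $B_+$ onto a domain of finite area. Let $u^1,\dots,u^m$ be bounded real solutions in $f(B_+)$ with $\tau\not\equiv0$. Suppose that $v=u\circ f$ belongs to $H^1(B_+)$ and has zero trace on the diameter. Then
\[
\Psi:=\log|\tau\circ f|+2M\log|f'|
\]
belongs to $L^1_{\rm loc}(B)$, and $\Delta\Psi+4|f'|^2\ge0$ in $B$ in the sense of distributions.
\end{lemma}

\begin{proof}
Let $p$ be the logarithmic potential of $4|f'|^2$, so that $\Delta p=4|f'|^2$.

Suppose first that $f$ extends conformally across the diameter. Then $v$ is smooth up to it. By Lemma \ref{Lbdry}(1), the function $g=i^m(\omega\circ f)f'^M$ is real on the diameter and satisfies $\partial_yg=i\partial_xg$ there. Hence $\partial_y\log|g|=0$ where $g\neq0$. By Lemma \ref{Lbdry}(2), $\partial_y\Psi=0$ at all points of the diameter where $\Psi$ is finite. Together with Lemma \ref{Ltoda}, this shows that $\Psi+p$ is subharmonic on the open set where it is finite. Being continuous with values in $[-\infty,\infty)$, it is subharmonic in $B$.

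In general put $f_\eps(\zeta)=f(\zeta+i\eps)$. The statement is local, so we may shrink $B$. By the Faber--Krahn inequality we may then assume that
\[
8\|f_\eps'\varphi\|^2\le\|\nabla\varphi\|^2\qquad\text{for }\varphi\in H^1_0(B_+)\text{ and small }\eps\ge0.
\]
So there is $v_\eps=v+\varphi_\eps$ with $\varphi_\eps\in H_0^1(B_+)$ and $\Delta v_\eps+4|f_\eps'|^2v_\eps=0$. Testing the equation for $\varphi_\eps$ with $\varphi_\eps$ gives
\[
\|\nabla\varphi_\eps\|\le C\|v\|_\infty\|f_\eps'-f'\|_{L^2(B_+)}\to0.
\]
Thus $v_\eps\to v$ with all derivatives, locally in $B_+$.

Let $\Psi_\eps$ and $p_\eps$ correspond to $f_\eps$ and the solutions $v_\eps\circ f_\eps^{-1}$. By the first part, $\Psi_\eps+p_\eps$ is subharmonic. These solutions are bounded in $L^2$. Interior estimates and Koebe's theorems therefore give $\Psi_\eps+p_\eps\le C+C\,|\log|y||$ on compact subsets of $B$, uniformly in $\eps$. By the mean value inequality the family is locally bounded above. Since $p_\eps\to p$ in $L^1$, a subsequence converges almost everywhere to $\Psi+p$, which is finite almost everywhere. The compactness theorem for subharmonic functions \cite[Theorem 4.1.9]{H} shows that $\Psi+p$ agrees almost everywhere with a subharmonic function.
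\end{proof}

\subsection{Quaternionic Wronskians}
We regard quaternions as matrices $q=\left(\begin{smallmatrix}a&b\\-\bar b&\bar a\end{smallmatrix}\right)$, with $|q|^2=\det q$. For smooth quaternion-valued functions $q_1,q_2,\dots$ of a real variable, let $w_j$ be the determinant of the $2j\times2j$ matrix $(q_a^{(b-1)})_{a,b\le j}$. Put $w_0=w_{-1}=1$.

To a real solution $u$, a point $x$ and a number $\ell>0$ we attach the function
\[
q_{u,x}(t):=\begin{pmatrix}u&\partial u\\-\db u&u\end{pmatrix}(x+\ell t).
\]
The horizontal derivative of $Y_n$ is $Y_{n+1}-Y_{n-1}$. Hence, for $q_a=q_{u^a,x}$, column operations give
\begin{equation}\label{wtau}
|w_m(t)|=\ell^{m(m-1)}|\tau(x+\ell t)|.
\end{equation}

\begin{lemma}\label{Lfactor}
Let $I$ be an interval of length at most $1/4$, and let $t_0\in I$. Suppose that none of $w_1,\dots,w_j$ vanishes on $I$, and that each varies there by a factor at most $2$. Then for some constant quaternions $c_i$ the function $g=q_{j+1}-\sum_{i\le j}c_iq_i$ satisfies
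\[
\sup_I|g|^2\le8\,\sup_I|w_{j+1}|\,/\,|w_j(t_0)|.
\]
\end{lemma}

\begin{proof}
We use the Frobenius factorisation. Put $T_1g=g$, $p_i=T_iq_i$ and $T_{i+1}g=((T_ig)p_i^{-1})'$. Multiplying all $q_a$ on the right by a function $p$ multiplies $w_i$ by $|p|^{2i}$. By induction,
\[
w_i/w_{i-1}=|p_1|^2\cdots|p_i|^2,\qquad|p_i|^2=w_iw_{i-2}/w_{i-1}^2,\qquad i\le j+1.
\]
In particular $p_1,\dots,p_j$ are invertible. Since $T_iq_a=0$ for $a<i$, we can choose $c_j,\dots,c_1$ in turn so that $T_ig(t_0)=0$ for $i\le j$. Then $T_{j+1}g=p_{j+1}$ and $T_ig=(\int_{t_0}^tT_{i+1}g)\,p_i$. Hence $\sup|g|\le4^{-j}\prod_{i\le j+1}\sup|p_i|$. It remains to note that $\sup|p_i|\le4|p_i(t_0)|$ for $i\le j$, and that $\sup|p_{j+1}|^2\le8\,w_{j-1}(t_0)w_j(t_0)^{-2}\sup w_{j+1}$.
\end{proof}

\section{Eigenfunctions near a rough boundary}

\subsection{Small Wronskians}
A continuum of diameter $s$ has capacity at least $s/4$. If it lies in the closed unit disc, then its harmonic measure in $B(0,3)$ is therefore at least $c/\log(4/s)$ on $\overline{B(0,2)}$. In particular, if $g$ is holomorphic with $|g|\le1$ in $B(0,8)$ and $I\subset[-1,1]$ is an interval, then
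\begin{equation}\label{two}
\sup_{|t|\le2}|g|\le\bigl(\sup_I|g|\bigr)^{c/\log(4/|I|)}.
\end{equation}

\begin{lemma}\label{Lsmall}
There is an absolute constant $C_0$ with the following property. Let $u\mapsto q_u$ be a linear map from a real Hilbert space to quaternion-valued functions on $[-1,1]$, whose entries extend holomorphically to $B(0,8)$ and are bounded there by $\|u\|$. Let $\sigma\ge\max\{m,2\}$. Suppose that
\[
|w_m|\le\exp(-C_0\,m\,\sigma\log\sigma)\quad\text{on }[-1,1]
\]
for all $m$-tuples of unit vectors. Then $\sup_{|t|\le2}|q_u|\le e^{-\sigma}\|u\|$ on a closed subspace of codimension at most $4m$.
\end{lemma}

\begin{proof}
In view of \eqref{two}, after multiplying $\sigma$ by a constant it suffices to obtain $\|q_u\|\le e^{-\sigma}\|u\|$ in the norm of $L^2(-1,1)$. Assume that this fails on every closed subspace of codimension at most $4m$.

Choose unit vectors $u^1,\dots,u^m$ as follows, writing $q_j=q_{u^j}$. Let $d_j$ be the supremum, over unit $u$, of the distance from $q_u$ to the left quaternionic span of $q_1,\dots,q_{j-1}$. By assumption $d_j>e^{-\sigma}$. Take $u^j$ at distance at least $d_j/2$. The Gram--Schmidt process gives $q_i=\sum_{j\le i}L_{ij}e_j$ with $|L_{ij}|\le d_j\le2|L_{jj}|$. For $g=\sum c_iq_i$ it follows that $|c_j|\le2e^\sigma\|g\|+2\sum_{i>j}|c_i|$, and so $\sum|c_i|\le3^me^\sigma\|g\|$. If one of the coefficients equals $1$, then \eqref{two} yields
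\begin{equation}\label{lowg}
\sup_I|g|\ge\exp\bigl(-C\sigma\log(4/|I|)\bigr).
\end{equation}

Put $\Lambda=C_0\sigma\log\sigma$. We show by induction that $\max_{[-1,1]}|w_i|>e^{-i\Lambda}$ for $1\le i\le m$, which contradicts the hypothesis. Suppose this holds for $1\le i\le j$, where $0\le j<m$.

By Cauchy's estimates, $|w_i|\le e^{m\Lambda}$ in $B(0,7)$. By the Poisson--Jensen formula, each $w_i$ with $i\le j$ has at most $Cm\Lambda$ zeros in $B(0,4)$. Moreover, $|w_i'/w_i|\le Cm\Lambda/s$ at points of $[-1,1]$ whose distance from these zeros is at least $s$, where $s\le1$. So there is an interval $I$ of length $c(m\Lambda)^{-3}$ satisfying the conditions of Lemma \ref{Lfactor}. Here $\log(4/|I|)\le C\log(C_0\sigma)$. If $C_0$ is large, Lemma \ref{Lfactor} and \eqref{lowg} give
\[
\sup_I|w_{i+1}|\ge2e^{-\Lambda}|w_i(t_0)|,\qquad0\le i\le j.
\]
For $i<j$ the left side is at most $2|w_{i+1}(t_0)|$. Hence $\sup_I|w_{j+1}|\ge2e^{-(j+1)\Lambda}$.
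\end{proof}

\subsection{The local number of eigenfunctions}
Let $F$ be a $K$-quasiconformal homeomorphism of $\C$ which is conformal in $\C_+$. Put $G=F(\C_+)$ and $\rho(x)=\dist(x,\partial G)$. We use the standard compactness and H\"older estimates for such maps \cite[Chapter 3]{AIM}.

Let $\EC$ be the space of real solutions in $H_0^1(G)$, with the $L^2$ norm. The heat kernel bound gives $\|u\|_\infty\le C\|u\|$ on $\EC$. For a closed subspace $\SC\subset\EC$ with orthonormal basis $\{e_i\}$ put
\[
\kappa_\SC(x):=\sum_ie_i(x)^2=\sup\{u(x)^2\;:\;u\in\SC,\ \|u\|\le1\}.
\]
Passing to a subspace of codimension $k$ decreases the integral of $\kappa_\SC$ over any set by at most $k$.

Fix $\delta\in(0,1)$, and put
\[
S=\{x\in G:\delta\le\rho(x)\le1/\delta\},\qquad\ell=\delta/100,\qquad I_x=x+[-\ell,\ell].
\]
For $x\in S$, expansion in Bessel functions shows that $q_{u,x}$ is holomorphic in $B(0,8)$ and bounded there by $C\|u\|$. In this subsection constants may depend on $K$ and $\delta$, and $R$ is sufficiently large.

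\begin{lemma}\label{Lprop}
Let $1\le L\le R$ and $m\le R^3$, and let $x,x'\in S$ with $|x-x'|\le L$. Let $\tau$ be formed from $m$ unit vectors of $\EC$. If $|\tau|\le e^{-X}$ on $I_x$, where $X\ge0$, then
\[
\log|\tau|\le-cX/\log R+C(m^2\log R+L^2)\quad\text{on }I_{x'}.
\]
\end{lemma}

\begin{proof}
We may assume that $\tau\not\equiv0$. Compose $F$ with a real affine map so that $F(0)$ is a boundary point nearest to $x$ and $|F(1)-F(0)|=C_1L$. If $C_1$ is large, then $B(x,2L)\subset F(B(0,1))$. The map $(F-F(0))/L$ is bi-H\"older on $B(0,5)$ with uniform constants. By Koebe's theorem, $|F'|$ is comparable to $(\rho\circ F)/y$. So on $B(0,4)\cap\C_+$ we have
\[
|\log|F'||+|\log\rho\circ F|\le C(\log R+|\log y|).
\]
Interior estimates give $|u_n|\le(Cm/\min\{1,\rho\})^{m+1}$ for $|n|\le m$. Hence the function $\Psi$ of Lemma \ref{Lreflect}, with $f=F$ and $B=B(0,4)$, satisfies
\[
\Psi\le Cm^2(\log R+|\log|y||).
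\]

The image of a disc of radius $s$ has area at most $CL^2s^c$. So the potential $p$ satisfies $|p|\le CL^2$. By Lemmas \ref{Ltoda} and \ref{Lreflect}, $\Psi+p$ coincides off the real axis with a subharmonic function in $B$. By the mean value inequality this function is at most $A:=C(m^2\log R+L^2)$ in $B(0,3)$.

On $F^{-1}(I_x)$ and $F^{-1}(I_{x'})$ we have $y\ge R^{-C}$, so that $\Psi+p$ differs there from $\log|\tau\circ F|$ by at most $CA$. Finally, $F^{-1}(I_x)$ is a continuum of diameter at least $R^{-C}$. The estimate of harmonic measure above completes the proof.
\end{proof}

\begin{theorem}\label{Tlocal}
Let $\theta=1/J$, where $J$ is a positive integer. For $R\ge R_0(K,\delta,\theta)$ and $x_0\in S$,
\[
\int_{S\cap B(x_0,R)}\kappa_\EC\,dx\le R^{1+2\theta}.
\]
\end{theorem}

\begin{proof}
Denote the integral by $n$, so that $n\le CR^2$, and assume that $n>R^{1+2\theta}$. Put $L_j=R^{1-j\theta}$. We construct points $x_j\in S$ and closed subspaces $\SC_j\subset\EC$ such that
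\begin{gather}
\int_{S\cap B(x_j,L_j)}\kappa_{\SC_j}\,dx\ge n_j:=c_j\,nR^{-2j\theta},\label{aj}\\
\sup_{|t|\le2}|q_{u,x_j}|\le e^{-\sigma_j}\|u\|\ \text{ on }\SC_j,\qquad\sigma_j:=c_j'\,n(\log R)^{-2j}.\label{bj}
\end{gather}
The constants $c_j,c_j'>0$ do not depend on $R$. For $j=0$ we require $q_{u,x_0}$ to vanish to order $[n/8]$ at $t=0$. These are at most $n/2$ real conditions, and \eqref{bj} follows from the Schwarz lemma.

Suppose that $x_j$ and $\SC_j$ have been constructed, where $j\le J$. Put $\nu=c\,n_jR^{-2\theta}$, with a small absolute constant $c$, and $m=\max\{1,[\nu/8]\}$. Then
\[
m\le C(1+nR^{-2\theta}),\qquad L_j^2/m\le CR^{2+2\theta}/n\le CR.
\]
Thus $m\log R+L_j^2/m=o(\sigma_j/\log R)$. By \eqref{wtau}, \eqref{bj} and Cauchy's estimates, every $m$-tuple of unit vectors of $\SC_j$ has $|\tau|\le e^{-m\sigma_j}$ on $I_{x_j}$. Lemma \ref{Lprop} now gives
\begin{equation}\label{tsmall}
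|\tau|\le\exp(-c\,m\sigma_j/\log R)\quad\text{on }I_x,\quad\text{for all }x\in S\cap B(x_j,L_j).
\end{equation}

If $\nu<8$, then $m=1$ and $\tau\ge u^2$. So $\kappa_{\SC_j}\le e^{-R}$ on $S\cap B(x_j,L_j)$, which contradicts \eqref{aj} because $n_j\ge c/R$.

Hence $\nu\ge8$. This forces $j<J$, since $n\le CR^2$. By a covering argument there is $x_{j+1}\in S\cap B(x_j,L_j)$ such that the integral of $\kappa_{\SC_j}$ over $S\cap B(x_{j+1},L_{j+1})$ is at least $\nu$. In view of \eqref{tsmall}, Lemma \ref{Lsmall} applies to a constant multiple of $u\mapsto q_{u,x_{j+1}}$, with $\sigma=c\,\sigma_j(\log R)^{-2}$. It gives a subspace $\SC_{j+1}\subset\SC_j$ of codimension at most $4m\le\nu/2$, and this subspace satisfies \eqref{aj} and \eqref{bj} for $j+1$. The construction therefore reaches $j=J$, where we obtain a contradiction.
\end{proof}

\section{Multiplicities}

\subsection{Proof of Theorems \ref{Tmult} and \ref{Tholes}}
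We take $\lambda=2$, so that $W=|\Omega|/\pi$. Holes consisting of one point can be filled without changing the spectrum. Let $u^1,\dots,u^n$ be linearly independent real eigenfunctions, and form $\tau$ from them.

\emph{The function $\tau$ does not vanish identically.} Otherwise apply Lemma \ref{Lfactor} to the first $w_{j+1}$ which vanishes identically on a horizontal segment. We obtain a nontrivial relation $\sum c_iq_{u^i,x}=0$ on a smaller segment. Let $(a_i,b_i)$ be the first row of $c_i$, and put $v=\sum a_iu^i$ and $w=\sum b_iu^i$. The relation says that the solution $v-\db w$ has zero Cauchy data on the segment. Hence $v=\db w$ and $\partial v=-w$ in $\Omega$. Since $v,w\in H_0^1(\Omega)$, their extensions by zero satisfy these equations in the whole plane. So $w$ is a solution in $L^2(\C)$, and the Fourier transform shows that $w=v=0$. This contradicts the independence of the $u^i$.

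Map a domain bounded by $h+1$ circles conformally onto $\Omega$, and let $\Sigma$ be its double. This is a closed Riemann surface of Euler characteristic $2(1-h)$. The eigenfunctions are bounded, and their pull-backs lie in $H_0^1$. By Lemmas \ref{Ltoda} and \ref{Lreflect},
\[
\mu:=\Delta\Psi+4|f'|^2
\]
is a positive measure in every chart, where $f$ is the conformal map written in that chart.

The expression $e^\Psi|d\zeta|^{n(n+1)}$ does not depend on the chart, and neither does $\mu$. If $e^\phi|d\zeta|$ is a smooth metric on $\Sigma$, then $\Psi-n(n+1)\phi$ is an integrable function on $\Sigma$, so its Laplacian has total mass zero. By the Gauss--Bonnet theorem,
\begin{equation}\label{pluecker}
\frac{\mu(\Sigma)}{8\pi}=W-(1-h)\,\frac{n(n+1)}2.
\end{equation}
For $h=0$ and $n=m$ this proves Theorem \ref{Tmult}.

For general $h$, let $1\le n<m$ and $p=[(m-n+1)/2]$. Vanishing to order $p$ at a point $x_0\in\Omega$ imposes $2p-1\le m-n$ conditions on a real solution. So we may assume that all of $u^1,\dots,u^n$ vanish there to order $p$. Then $Y_j$ and $Y_{1-j}$ are $O(|x-x_0|^{p-j})$ for $1\le j\le n$, and $\tau$ vanishes at $x_0$ to an order $\nu\ge2np-n(n+1)$. The measure $\mu$ has an atom of mass at least $2\pi\nu$ at each of the two points over $x_0$. Now \eqref{pluecker} gives $np\le W+hn(n+1)/2$, and so
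\[
m\le2W/n+(h+1)n+h.
\]
This inequality is trivial for $n\ge m$. Taking the least integer $n\ge\sqrt{2W/(h+1)}$ proves Theorem \ref{Tholes}.\qed

\subsection{A matrix model}
The domains in Theorem \ref{Tsharp} consist of $m(m+1)/2$ discs joined by thin channels to a small central disc. Following the method of Colin de Verdi\`ere \cite{CdV}, we first find a limiting matrix whose kernel can be preserved under perturbations. For distinct real numbers $x_j$, let $K$ be the matrix with zero diagonal and $K_{jl}=-(x_j-x_l)^{-2}$ for $j\neq l$.

\begin{lemma}\label{Lmatrix}
Let $n=m(m+1)/2$. There are distinct $x_1,\dots,x_n\in\R$ and a smooth $\R^n$-valued function $a(E)$, defined for small real symmetric matrices $E$, such that $K+E+\diag a(E)$ has kernel of dimension $m$.
\end{lemma}

\begin{proof}
The case $m=1$ is trivial. We pass from $m$ to $m+1$ by adding $m+1$ points $\xi+\delta p$, where $p=0,\dots,m$ and $\delta$ is small.

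\emph{Step 1.} Put $Q(z)=\prod_{p=0}^m(z-p)$ and $w^0_p=Q'(0)/Q'(p)$. Then $\sum_pw^0_pp^r=0$ for $0\le r<m$. Let $B$ have off-diagonal entries $-(p-q)^{-2}$, and choose its diagonal $b^0$ so that $Bw^0=0$. We claim that $w^0$ spans the kernel.

Put $F_v(z)=\sum v_p/(z-p)$. The equation $Bv=0$ means that at each $p$ the Laurent coefficient of $z-p$ in $F_v$ equals $-b_p^0v_p$. So $F_vF_{w^0}'$ has no residues. Write $F_v=P/Q$ with $\deg P\le m$. Since $F_{w^0}$ is a multiple of $1/Q$, the function $PQ'/Q^3$ has no residues, and hence neither has $P'/Q^2$. Its primitive vanishing at infinity is $O(z^{-m-2})$ and is a polynomial divided by $Q$. It is therefore zero, and $P$ is constant, as claimed.

As $w_0^0=1$, the block $B'=(B_{pq})_{p,q\ge1}$ is invertible. Let its diagonal $b=(b_1,\dots,b_m)$ vary near $(b_1^0,\dots,b_m^0)$. Define $w(b)$ by $w_0=1$ and $(Bw)_p=0$ for $p\ge1$. These equations can be solved for $b$, because all $w_p^0$ are nonzero. So $b\mapsto(w_1,\dots,w_m)$ is a local diffeomorphism.

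\emph{Step 2.} For $v\in\R^n$ put $\phi_v(z)=\sum v_j(z-x_j)^{-2}$. As $v$ runs over a basis of the kernel of $K+\diag a(0)$, these functions are independent. Choose a real $\xi\ne x_1,\dots,x_n$ where their Wronskian is not zero.

Leave out the point $p=0$ for the moment. The matrix of the other points has the form
\[
A'=\begin{pmatrix}K+\diag a&Z\\Z^T&\delta^{-2}B'\end{pmatrix},\qquad(Z^Tv)_p=-\phi_v(\xi+\delta p).
\]
Take $a=a(-\delta^2ZB'^{-1}Z^T)$. Then the kernel of $A'$ consists of the vectors $(v,-\delta^2B'^{-1}Z^Tv)$, where $v$ runs over an $m$-dimensional space depending smoothly on $(b,\delta)$, including $\delta=0$. This space has a smooth basis $v_0,\dots,v_{m-1}$ with $\phi_{v_r}(\xi+t)=t^r+O(t^m)$.

The column of the omitted point is orthogonal to the kernel of $A'$ if and only if
\begin{equation}\label{moments}
\delta^{-r}\sum_{p=0}^mw_p(b)\,\phi_{v_r}(\xi+\delta p)=0,\qquad0\le r<m.
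\end{equation}
These equations are smooth at $\delta=0$, where they become $\sum w_p(b)p^r=0$. By Step 1 and the implicit function theorem they have a nondegenerate solution $b$ for small $\delta$. The omitted column then lies in the range of $A'$. So there is a unique value of the last diagonal entry for which the full matrix has the same rank as $A'$. Its kernel has dimension $m+1$.

\emph{Step 3.} Fix such a $\delta\ne0$ and perturb the full matrix. The Schur complement in $A'$ and the orthogonality conditions depend smoothly on the perturbation, and the solution of \eqref{moments} is nondegenerate. So $b$, $a$ and the last diagonal entry can be chosen as smooth functions of the perturbation.
\end{proof}

\subsection{Proof of Theorem \ref{Tsharp}}
Here $\lambda=1$. Take $n$ and $x_j$ from Lemma \ref{Lmatrix}. Let $H=B(0,\eta)$ with $\eta<1$, and put $e_j=(x_j-i)/(x_j+i)$ and $z_j=\eta e_j$. Define
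\[
O_j=B(Le_j,r_j),\qquad T_j=\{(t+is)e_j:0<t<L,\ |s|<\eps\},
\]
and let $\Omega$ be the union of $H$ and all the $O_j$ and $T_j$. The vector $r$ of radii runs over the cube $[j_0-\varkappa,j_0+\varkappa]^n$. We fix $L$ so large that each $\overline{O_j}$ is disjoint from the other closed discs and channels. Then $\Omega$ is simply connected for small $\eps$. The small parameters are chosen in the order $\varkappa$, $\eta$, $\eps$, and we have $|\Omega|/4\pi\le An$. It remains to choose $r$.

\emph{Reduction to a matrix.} Put $B_j=B(Le_j,1)$ and $\mathfrak q[u]=\int(|\nabla u|^2-u^2)$. For small $\varkappa$ the form $\mathfrak q$ is coercive on those functions in $H_0^1(H\cup\bigcup O_j)$ whose integrals over all $B_j$ vanish. As $\eps\to0$, bounded sequences in $H_0^1(\Omega)$ have subsequences converging in $L^2$ to elements of $H_0^1(H\cup\bigcup O_j)$. So the same coercivity holds in $H_0^1(\Omega)$, uniformly for small $\eps$. All limits below are uniform in $r$, because they hold along every convergent sequence of radii.

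Let $w_j\in H_0^1(\Omega)$ minimise $\mathfrak q$ under the conditions $\int_{B_j}w_j=1$ and $\int_{B_l}w_j=0$ for $l\ne j$. Then
\[
(-\Delta-1)w_j=\sum_l\Theta_{jl}1_{B_l},\qquad\Theta_{jl}=\mathfrak q(w_j,w_l),
\]
and the eigenspace of the eigenvalue $1$ is isomorphic to $\ker\Theta$. For fixed $\eps$, both $w_j$ and $\Theta$ are continuous in $r$.

As $\eps\to0$, $w_j$ converges in $H^1$ to the corresponding minimiser on $O_j$, which is close to a positive multiple of the ground state. So for small $\eps$ we have $w_j>0$ on $\partial B_j$, and
\begin{equation}\label{faces}
\Theta_{jj}\ge c\ \text{ if }r_j=j_0-\varkappa,\qquad\Theta_{jj}\le-c\ \text{ if }r_j=j_0+\varkappa.
\end{equation}

\emph{The functions $w_j$ in the central disc.} Fix $s\ll\eta$ such that the discs $B(z_l,3s)$ are disjoint. Put $A_j=H\cap\{s<|z-z_j|<2s\}$. Let $P_j$ be the Poisson kernel of $\Delta+1$ in $H$ with pole $z_j$, and put
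\[
\delta_j=\|w_j\|_{L^2(A_j)}/\|P_j\|_{L^2(A_j)}.
\]
Then $\delta_j>0$ by unique continuation, and $\delta_j\to0$. We claim that $w_j/\delta_j\to P_j$ in $C^1$ on compact subsets of $\overline H\setminus\{z_1,\dots,z_n\}$.

The set $A_j$ separates $\Omega$. Let $\varphi$ be a Lipschitz cut-off equal to $0$ on the side of $O_j$ and to $1$ on the other side. Then $\mathfrak q(w_j,\varphi^2w_j)=0$, so $\mathfrak q[\varphi w_j]=\int|\nabla\varphi|^2w_j^2\le C\delta_j^2$. By coercivity, $\varphi w_j/\delta_j$ is bounded in $H^1$.

In $\Omega\setminus\bigcup\overline{B_l}$ write $w_j/\delta_j=w^++w'$. Both terms are annihilated by $\Delta+1$. The first carries the boundary values on $\partial B_j$, and the second those on the other $\partial B_l$. Coercivity shows that $w^+\ge0$ and that $w'$ is bounded in $H^1$. A weak limit of $w'$ in $H$ lies in $H_0^1(H)$ and solves the equation, so it is zero.

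In $H$ the function $w^+$ is the Poisson integral of a positive measure carried by the mouths of the channels. Its mass is bounded, because $\|w^+\|_{L^2(A_j)}$ is. So every limit of $w^+$ has the form $\sum c_lP_l$. The $H^1$ bound near $z_l$ gives $c_l=0$ for $l\ne j$, and the normalisation gives $c_j=1$. Elliptic estimates now prove the claim.

\emph{The off-diagonal entries.} Let $l\ne j$. Apply Green's formula to the part of $\Omega$ which is cut off by the arc $\gamma_l=H\cap\partial B(z_l,s)$ and contains $O_l$. We obtain
\[
\frac{\Theta_{jl}}{\delta_j\delta_l}
=\frac1{\delta_j\delta_l}\int_{\gamma_l}(w_j\partial_\nu w_l-w_l\partial_\nu w_j)
\to\int_{\gamma_l}(P_j\partial_\nu P_l-P_l\partial_\nu P_j)=-g_{jl}.
\]
Here $g_{jl}$ is the inward normal derivative of $P_j$ at $z_l$, as one sees by shrinking the arc. As $\eta\to0$, scaling and the Poisson kernel of the Laplacian give
\[
g_{jl}\sim\frac1{\pi|z_j-z_l|^2}=\frac{(1+x_j^2)(1+x_l^2)}{4\pi\eta^2(x_j-x_l)^2}.
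\]
Put $s_j=\delta_j(1+x_j^2)/(2\sqrt\pi\,\eta)$. For small $\eta$, and then small $\eps$, we have
\[
\Theta_{jl}=s_js_l\,(K+E(r))_{jl},\qquad j\ne l,
\]
where $E(r)$ is continuous, has zero diagonal and is as small as we please.

Since $s_j\to0$, \eqref{faces} and the Poincar\'e--Miranda theorem give a vector $r$ with $\Theta_{jj}=s_j^2a_j(E(r))$ for all $j$. For this $r$, Lemma \ref{Lmatrix} shows that $\dim\ker\Theta=m$.\qed

\section{Asymptotics of the remainder}

\subsection{Proof of Theorem \ref{Tcluster}}
Take sequences $\lambda<\lambda'$ with $\lambda\to\infty$ and $\lambda'/\lambda\to1$. Dilate $\Omega$ by the factor $\lambda/2$, obtaining $\Omega^\lambda$, and let $\rho$ be the distance to its boundary. Then
\[
|\{x\in\Omega^\lambda:\rho\le r\}|\le C\lambda^Dr^{2-D},\qquad r>0.
\]
Let $e_\lambda(x)$ be the diagonal of the spectral projection of $\sqrt{-\Delta}$ on $\Omega^\lambda$ for the interval $[2,2\lambda'/\lambda)$. Then
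\[
\RC(\lambda')-\RC(\lambda)=\int_{\Omega^\lambda}(e_\lambda-\epsilon_\lambda)\,dx,\qquad\epsilon_\lambda=\frac{(\lambda'/\lambda)^2-1}\pi\to0.
\]
We have $0\le e_\lambda\le C$. The pointwise Weyl law gives $|e_\lambda-\epsilon_\lambda|\le C/\rho$ for $\rho\ge1$, with an absolute constant; see \cite[Section 2]{FL}. So the regions $\rho<\delta$ and $\rho>1/\delta$ contribute at most $C\lambda^D(\delta^{2-D}+\delta^{D-1})$. On the remaining region $S^\lambda$ the integral of $\epsilon_\lambda$ is $o(\lambda^D)$.

Fix a large $R>1/\delta$. A disc of radius $R/2$ centred in the quasidisc $\Omega^\lambda$ meets it in a set of area at least $cR^2$. Hence $S^\lambda$ is covered by $C(\lambda/R)^D$ discs of radius $R$ centred in $S^\lambda$. Choose one, $B(x_\lambda,R)$, for which the integral of $e_\lambda$ over its intersection with $S^\lambda$ is largest. Move the origin to a boundary point nearest to $x_\lambda$.

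Then $\Omega^\lambda$ is the image of a large disc in $\C_+$, tangent to $\R$ at $0$, under a $K$-quasiconformal map $F_\lambda$ of $\C$. This map is conformal in that disc and can be normalised by $F_\lambda(0)=0$ and $|F_\lambda(1)|=1$. Along a subsequence, $F_\lambda^{\pm1}\to F^{\pm1}$ locally uniformly and $x_\lambda\to x_0\in S$, in the notation of Section 3.

We claim that $\limsup e_\lambda\le\kappa_\EC$ in $G$. Indeed, $e_\lambda(x)=u_\lambda(x)^2$ for a real unit vector $u_\lambda$ in the range of the projection. Extended by zero, these functions are bounded in $H^1(\C)$, and $\|(\Delta+4)u_\lambda\|_{L^2(\Omega^\lambda)}\to0$. A subsequence converges weakly in $H^1(\C)$, and locally uniformly in $G$, to a function $u$ with $\|u\|\le1$. It is a solution in $G$ and vanishes almost everywhere outside $G$. The complement of $G$ has positive lower density at every boundary point. So $u$ vanishes quasi-everywhere on it, and $u\in H_0^1(G)$ \cite[Theorem 9.1.3]{AH}. This proves the claim.

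By Fatou's lemma and Theorem \ref{Tlocal}, applied to $B(x_0,2R)$,
\[
\limsup\lambda^{-D}|\RC(\lambda')-\RC(\lambda)|\le C(\delta^{2-D}+\delta^{D-1})+CR^{1+2\theta-D}.
\]
Take $2\theta<D-1$, let $R\to\infty$, and then let $\delta\to0$.\qed

\subsection{Plane waves and Brownian loops}
Now let $\Omega\subset\R^d$ be any open set of finite measure. Define the nonincreasing function
\[
k(s):=\inf_{w\in H_0^1(\Omega)}\int_\Omega\bigl(|1-w|^2+s^{-2}|\nabla w|^2\bigr)\,dx.
\]
As in the proof of Berezin's inequality \cite{Be}, we compute traces by means of plane waves.

\begin{lemma}\label{Lwaves}
If $0\le a<b$, then $\RC(b)-\RC(a)\ge-C_d\,b^{d-1}\int_0^{b-a}k(s)\,ds$.
\end{lemma}

\begin{proof}
Put $P=\sqrt{-\Delta}$, $f_\xi=e^{i\xi\cdot x}$ and $g=wf_\xi$, where $w\in H_0^1(\Omega)$. For $v\in H_0^1(\Omega)$, integration by parts gives
\[
(Pg,Pv)-|\xi|^2(g,v)=\int f_\xi\,\nabla w\cdot(\nabla\bar v-i\xi\bar v)\,dx.
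\]
The right side is at most $2\|\nabla w\|\,\|(P+|\xi|)v\|$ in modulus. Taking $v=(P+|\xi|)^{-1}(P-|\xi|)g$, we get $\|(P-|\xi|)g\|\le2\|\nabla w\|$. Hence the part of $f_\xi$ with $|P-|\xi||\ge s$ has squared norm at most $5k(s)$. By Plancherel's theorem,
\begin{align*}
(2\pi)^d(N(b)-N(a))&=\int\|1_{[a,b)}(P)f_\xi\|^2\,d\xi\\
&\ge\int_{a<|\xi|<b}\bigl(|\Omega|-5k(\min\{|\xi|-a,b-|\xi|\})\bigr)\,d\xi.\qedhere
\end{align*}
\end{proof}

\begin{lemma}\label{Lloops}
We have $k(s)\le C_d\,\LC(1/s)$.
\end{lemma}

\begin{proof}
Let $t=s^{-2}$, and let $X$ be Brownian motion with generator $\Delta$. Take $w=e^{t\Delta}1$. Since $(1-e^{-x})^2+xe^{-2x}\le2(1-e^{-x})$ for $x\ge0$, the spectral theorem gives
\[
k(s)\le2\,(1,1-e^{t\Delta}1)=2\,\mathbb E\,V(X[0,t]).
\]
Let $T$ be the minimum of $t/2$ and the exit time from the ball of radius $\sqrt t$. Repeating this stopping rule cuts the path into independent copies of $X[0,T]$. The expected number of pieces needed to reach time $t$ depends only on $d$. As $V$ is subadditive under concatenation, Wald's identity gives $\mathbb EV(X[0,t])\le C_d\,\mathbb EV(X[0,T])$.

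Up to time $T$, the bridge of duration $t$ has density $p(t-T,X_T)/p(t,0)\ge e^{-1/2}$ with respect to $X$, where $p$ is the free heat kernel. So $\mathbb EV(X[0,T])\le e^{1/2}\LC(\sqrt t)$.
\end{proof}

\subsection{Proof of Theorem \ref{TWB}}
The Feynman--Kac formula for the heat trace reads
\begin{equation}\label{FK}
\int_0^\infty2t\sigma e^{-t\sigma^2}\RC(\sigma)\,d\sigma=-(4\pi t)^{-d/2}\LC(\sqrt t)\le0.
\end{equation}
Put $E(\lambda)=\lambda^{d-1}\int_0^\lambda k$. Then $E(\sigma)\le\max\{1,\sigma/\lambda\}^dE(\lambda)$. Lemma \ref{Lwaves} with $a=0$ gives $\RC\ge-CE$. So \eqref{FK} with $t=\lambda^{-2}$ shows that the mean of $\RC$ over $[\lambda,2\lambda]$ is at most $CE(\lambda)$. On this interval $\RC(\lambda)\le\RC(\sigma)+CE(\lambda)$, again by Lemma \ref{Lwaves}. Thus $|\RC|\le CE$, and Lemma \ref{Lloops} gives \eqref{loop}.

Both implications from $\RC$ to $\LC$ follow from \eqref{FK}. Conversely, suppose that $\LC(r)=O(r^{d-D})$, and put $\RC_\lambda(a)=\lambda^{-D}\RC(a\lambda)$. By \eqref{loop} and the two lemmas,
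\begin{equation}\label{slow}
|\RC_\lambda(a)|\le Ca^D,\qquad\RC_\lambda(b)-\RC_\lambda(a)\ge-Cb^{d-1}(b-a)^{D-d+1}
\end{equation}
for $0<a<b$. The first estimate says that $\RC(\lambda)=O(\lambda^D)$.

Suppose now that $r^{D-d}\LC(r)$ has the stated limit. By \eqref{FK} and the uniqueness theorem for the Laplace transform, every weak limit of $\RC_\lambda$ as $\lambda\to\infty$ equals $-ca^D$. By \eqref{slow}, $\RC_\lambda(1)$ is bounded below by the mean of $\RC_\lambda$ over $[1-\eps,1]$ and above by its mean over $[1,1+\eps]$, up to $C\eps^{D-d+1}$. Since $D>d-1$, it follows that $\RC_\lambda(1)\to-c$.\qed

\subsection{Proof of Corollary \ref{CHolder}}
For every positive value of $a_3/a_1$, the equations
\[
a_1+a_2+a_3=1,\qquad a_1^\alpha-a_2^\alpha+a_3^\alpha=1
\]
have a positive solution. Only countably many triples with sum $1$ have logarithms in a discrete subgroup of $\R$. Choose a solution which is not among them.

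By the contraction principle there is a continuous function $f$ on $[0,1]$ with $f(0)=0$, $f(1)=1$ and
\begin{gather*}
f(a_1x)=a_1^\alpha f(x),\qquad f(1-a_3-a_2x)=1-a_3^\alpha+a_2^\alpha f(x),\\
f(1-a_3+a_3x)=1-a_3^\alpha+a_3^\alpha f(x).
\end{gather*}
Iteration divides $[0,1]$ into basic intervals $I$, and the oscillation of $f$ on $I$ is a fixed multiple of $|I|^\alpha$. Hence $f\in\mathrm{Lip}_\alpha$.

Let $o_\eps(x)$ be the mean of $f$ over $[x,x+\eps]$ minus its minimum there. Put $g(\eps)=\int_0^{1-\eps}o_\eps$ for $\eps<1$, and $g(\eps)=0$ otherwise. The function
\[
g(\eps)-\sum_ia_i^{1+\alpha}g(\eps/a_i)
\]
is continuous, nonnegative, not identically zero and $O(\eps^{1+\alpha})$. The key renewal theorem \cite[Section XI.1]{F}, with the weights $a_i$, gives $\eps^{-\alpha}g(\eps)\to\gamma>0$. By scaling the same holds on every basic interval, with limit $\gamma|I|$. So the bounded functions $\eps^{-\alpha}o_\eps$ converge weakly to the constant $\gamma$.

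Take a smooth bounded domain which coincides with $\{x_d<0\}$ in the cube $(-2,2)^d$. In this cube replace it by $\{x_d<\chi(x')f(x_1)\}$, where $x'=(x_1,\dots,x_{d-1})$ and $\chi\in C_0^\infty((0,1)^{d-1})$ is small, nonnegative and not identically zero. The result is a $\mathrm{Lip}_\alpha$-domain.

Let $I$ be the range of the first coordinate of $\beta$. As $r\to0$,
\begin{align*}
V(r\beta)&=\int\chi(x')\Bigl(f(x_1)-\min_{x_1+rI}f\Bigr)dx'+O(r)\\
&=\int\chi(x')\,o_{r|I|}(x_1)\,dx'+O(r).
\end{align*}
In the second step the translations and the averaging have been moved onto $\chi$. Thus $r^{-\alpha}V(r\beta)\to\gamma|I|^\alpha\int\chi$. Also $r^{-\alpha}V(r\beta)\le C(\operatorname{diam}\beta)^\alpha$. By dominated convergence $r^{-\alpha}\LC(r)$ has a positive finite limit, and Theorem \ref{TWB} applies with $D=d-\alpha$.\qed

\section{Remarks and open problems}

\subsection{Comparison of the remainder estimates}
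The choice $w=\min\{1,s\dist(x,\partial\Omega)\}$ gives $k(s)\le2|\Omega_{1/s}|$. So the inequality $|\RC|\le CE$ also contains \eqref{NS}. Unlike \eqref{NS}, the estimate \eqref{loop} is unaffected by sets of zero capacity, and it detects the true order of the remainder whenever that order lies in $(d-1,d)$.

\subsection{The best constant}
Let $W_m$ be the infimum of $\lambda^2|\Omega|/4\pi$ over simply connected domains and eigenvalues of multiplicity $m$. We have shown that
\[
1\le\frac{2W_m}{m(m+1)}\le\frac{j_0^2}4.
\]
For $m=1$ the upper bound is attained, by the Faber--Krahn inequality. For $m=2$ the second eigenvalue of the disc gives the smaller value $1.22\ldots$ We do not know whether the ratio tends to $1$ as $m\to\infty$.

\subsection{Other boundary conditions and dimensions}
Lemma \ref{Lbdry} uses the Dirichlet condition through \eqref{flag}, and Section 2 as a whole uses the complex structure of the plane. We do not know whether Theorem \ref{Tcluster} holds for the Neumann Laplacian, or for domains with two-sided regular geometry in higher dimensions. Its proof gives no explicit modulus of continuity.

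\end{document}
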